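\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title{Elementary non-lattice billiards with optimal dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an elementary proof of the theorem of Cohen and Weiss that a
parking garage can satisfy the Veech dichotomy without unfolding to a
lattice surface. The example is a rectangle with two barriers, and the
proof uses no Teichm\"uller theory. Combined with Veech's original
results, the same argument also produces a genuine polygon with these
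properties.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

A \emph{parking garage} is a polygonal billiard table which is allowed
to overlap itself. Formally, it consists of a compact connected surface
with boundary $N$ and an immersion $h:N\to\R^2$ taking $\partial N$ to
finitely many segments. As in \cite{CW}, there is no upper bound on the
angle at a corner, so $h$ need not be locally injective there. The
garage is a \emph{polygon} when $h$ is an embedding. It is
\emph{rational} when the linear parts of the reflections in its edges
generate a finite group.

Billiard trajectories in a rational garage $\cQ$ unfold to straight
lines on a translation surface $M_\cQ$; see \cite{ZK, MT}. One says that
$\cQ$ has \emph{optimal dynamics} if the flow in each direction is
either completely periodic or uniquely ergodic, and that $\cQ$ is a
\emph{lattice} garage if the Veech group of $M_\cQ$ is a lattice in
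$\SL_2(\R)$. Veech \cite{V89} proved that the lattice property implies
optimal dynamics. Smillie and Weiss \cite{SW} showed that the converse
fails for translation surfaces, and Cohen and Weiss \cite{CW} that it
fails for billiards:

\begin{thm}[Cohen--Weiss]\label{thm: main}
There exist parking garages which have optimal dynamics and are not
lattice garages.
\end{thm}

The garages in \cite{CW} unfold to covers of the double regular $n$-gon
with a single branch point. The proof there relies on the lattice
property of the double $n$-gon, on the theorem of \cite{SW} about such
covers (and through it on Masur's criterion \cite{Ma}), and on results
of Hubert and Schmidt about aperiodic points.

Our proof needs none of these. Allowing several branch points lets us
use a torus as the base, and the only dynamical and arithmetic inputs
are then Weyl's equidistribution theorem and Dirichlet's approximation
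theorem. The idea is that rational points of a torus stay apart under
renormalization. If they form a majority of the branch points, one of
them is always isolated, and it ties the sheets of the cover together.
We obtain an uncountable family of examples, different from those of
\cite{CW} and shown on the left in Figure~\ref{fig: tables}. The
complete proof is in \S\S\ref{sec: prelim}--\ref{sec: barriers}.

\begin{figure}[ht]
\begin{tikzpicture}[scale=1.15]
\draw[thick,fill=black!8] (-.5,0) rectangle (.5,3);
\draw[line width=2pt] (0,0)--(0,.55);
\draw[line width=2pt] (0,1)--(0,2);
\node[left] at (-.5,0) {$0$};
\node[left] at (-.5,.55) {$\alpha$};
\node[left] at (-.5,1) {$1$};
\node[left] at (-.5,2) {$2$};
\node[left] at (-.5,3) {$3$};
\begin{scope}[shift={(4.5,1.5)},scale=2.2]
\draw[thick,fill=black!8]
 (0,0)--(.809,0)--(0,.588)--(-.809,0)--(0,-.588)--cycle;
\draw[dashed] (0,.588)--(0,0)--(-.809,0);
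\node[below right] at (0,0) {$O$};
\node[right] at (.809,0) {$A$};
\node[above] at (0,.588) {$B$};
\node[left] at (-.809,0) {$-A$};
\node[below] at (0,-.588) {$-B$};
\end{scope}
\end{tikzpicture}
\caption{Two non-lattice tables with optimal dynamics.}
\label{fig: tables}
\end{figure}

Cohen and Weiss left open whether an example can be a polygon, and we
know of no answer in the literature. Cohen \cite{C} ruled this out for
covers with one branch point, built from the lattice polygons known at
the time. Our argument is not subject to that restriction, and in
\S\ref{sec: polygons} we use it to show:

\begin{thm}\label{thm: polygon}
There exist pentagons which have optimal dynamics and are not lattice
polygons.
\end{thm}

One of them appears on the right in Figure~\ref{fig: tables}. This gives
a second proof of Theorem~\ref{thm: main}, with neither barriers nor
overlaps, at the price of quoting \cite{V89}.

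\subsection{Relation to earlier work}
The plan of branching over an aperiodic point of a lattice surface comes
from \cite{HS04, SW, CW}. The rectangle with one barrier is the standard
billiard model for the skew products of Veech \cite{V69}; see \cite{MT}.
The proof of Proposition~\ref{prop: criterion} combines two known ideas.
One is Furstenberg's reduction of unique ergodicity of an extension to
ergodicity \cite{Fu}. The other is the use of well separated
discontinuities of step cocycles over rotations \cite{V69, Me, CP}. The
proposition can also be viewed as an elementary case of the principle
that a flow is ergodic if the renormalized surfaces do not fall apart,
for which see \cite{Ma, Mc}, and \cite{HT, FH} for covers. In
\S\ref{sec: polygons}, obtaining a cover from a tiling by reflections
follows Vorobets \cite{Vo}, and the use of the center of the $n$-gon to
destroy the lattice property follows Hubert and Schmidt \cite{HS00}.

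\section{Preliminaries}\label{sec: prelim}

This section fixes terminology and proves the one dynamical statement
that we need. Background on translation surfaces can be found in
\cite{MT}.

Translation surfaces are compact and connected, and their
\emph{singularities} are the points of cone angle greater than $2\pi$.
The \emph{Veech group} consists of the derivatives of the
orientation-preserving affine automorphisms. These automorphisms permute
the singularities, so the Veech group permutes the holonomy vectors of
saddle connections. An orbit of a straight-line flow is \emph{complete}
if it never meets a singularity. The flow is \emph{completely periodic}
if every complete orbit is periodic, and \emph{uniquely ergodic} if every
complete orbit is equidistributed with respect to area. In the second
case area is an ergodic measure.

A \emph{translation cover} $F:M'\to M$ is a branched cover given by
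translations in charts. It is \emph{totally ramified} over $w$ if $w$
has only one preimage. Complete orbits project to complete orbits and
the fibers are finite, so a direction which is completely periodic on
$M$ is also completely periodic on $M'$.

Let $W\subset M$ be a finite set of nonsingular points. We say that $W$
is \emph{spread out} in the direction of a vector $v$ if there are a
vector $e$ transverse to $v$ and a constant $c>0$ with the following
property. For some arbitrarily small values of $\delta>0$, and
$L=c/\delta$, the parallelograms
$$
R_w=\{w+se+tv:\ |s|<\delta,\ |t|<L\},\qquad w\in W,
$$
are embedded in $M$, free of singularities, and pairwise disjoint.

\begin{prop}\label{prop: criterion}
Let $F:M'\to M$ be a translation cover which is totally ramified over
every point of $W$, and has fewer than $\#W$ nonsingular branch points
outside $W$. Suppose that in direction $v$ the flow on $M$ is uniquely
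ergodic and $W$ is spread out. Then the flow on $M'$ in direction $v$ is
uniquely ergodic.
\end{prop}

\begin{proof}
Let $d$ be the degree of $F$, and let $\mu,\mu'$ be the area measures on
$M,M'$, normalized to have mass one. Let $\nu$ be a weak-$*$ limit of
time averages along a complete orbit in $M'$. We must show that
$\nu=\mu'$.

By hypothesis $F_*\nu=\mu$, so $\nu(E)\le\mu(F(E))\le d\,\mu'(E)$ for
every Borel set $E$. Thus $\nu=f\mu'$, where $f$ is bounded and has mean
$1$ on almost every fiber. Each time-$t$ map is continuous off a finite
union of segments, which is $\nu$-null, so $\nu$ is invariant. Hence $f$
is invariant, and after replacing it by the upper limit of its time
averages we may assume that it is constant along complete orbits. The
function
$$
z\longmapsto\max_{F^{-1}(z)}f-\min_{F^{-1}(z)}f
$$
is invariant under the flow on $M$, so it equals a constant $\kappa$
almost everywhere. It suffices to show that $\kappa=0$.

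Take $\delta$ and $L$ as in the definition. By the pigeonhole principle,
some $R_w$ contains no branch point other than $w$. Let
$$
U=\{w+se+tv:\ -\delta<s<0,\ -L<t<0\}.
$$
For $z\in U$, the boundary of the parallelogram with corners
$$
z,\qquad z+\delta e,\qquad z+\delta e+Lv,\qquad z+Lv
$$
lies in $R_w$ and winds once around $w$. Since $F$ is totally ramified
over $w$, the preimage of this loop is a \emph{single} closed curve,
passing through all of $F^{-1}(z)$. For almost every $z$, the function
$f$ is constant on each side of this curve parallel to $v$. Summing the
changes of $f$ over the other sides gives
$$
\kappa\ \le\sum_{y\in F^{-1}(\{z,\,z+Lv\})}|f(y+\delta e)-f(y)|.
$$
The sets $U$ and $U+Lv$ are disjoint and have area $c\,|\det(e,v)|$.
Integrating over $z\in U$ with respect to area, we obtain
$$
\kappa\,c\,|\det(e,v)|\ \le\int_{M'}|f(y+\delta e)-f(y)|\,dy .
$$
The right side tends to $0$ with $\delta$. Indeed this is clear for
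continuous functions, these are dense in $L^1$, and the flow in
direction $e$ preserves area. The left side does not depend on $\delta$,
so $\kappa=0$.
\end{proof}

Finally we recall the unfolding. Let $\cQ=(h:N\to\R^2)$ be a rational
garage and $G$ its finite reflection group. Then $M_\cQ$ is the quotient
of $N\times G$ in which $(z,g)$ is identified with $(z,gr)$ whenever $z$
lies on an edge whose reflection has linear part $r$. The charts are the
maps $(z,g)\mapsto g\,h(z)$. A corner of angle $k\pi/m$, with $k,m$
coprime, gives points of cone angle $2\pi k$. The map
$(z,g)\mapsto(z,g^{-1}v)$ carries the flow in direction $v$ to the
billiard flow, so it is enough to verify optimal dynamics on $M_\cQ$.

\section{Non-lattice dynamically optimal rectangles with barriers}
\label{sec: barriers}

Theorem~\ref{thm: main} is a consequence of the following statement.

\begin{thm}\label{thm: barriers}
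Let $\alpha\in(0,1)$ be irrational, and let $\cQ$ be obtained by cutting
the rectangle $[-\frac12,\frac12]\times[0,3]$ along the segments
$\{0\}\times[0,\alpha]$ and $\{0\}\times[1,2]$. Then $\cQ$ is a rational
parking garage with optimal dynamics, and it is not a lattice garage.
\end{thm}

\begin{proof}
The cut rectangle is a compact annulus $N$, and $h$ is its natural map
to the plane. The three tips of the barriers have angle $2\pi$, the
other corners are right angles, and $G=\{\diag(\pm1,\pm1)\}$.

\emph{The cover.}
Let $\Lambda=\Z\times6\Z$. Every edge lies on one of the lines $x=0$,
$x=\pm\frac12$, $y=0$, $y=3$, and the linear part of the reflection in
such a line moves each point of the line by an element of $\Lambda$.
Therefore $F(z,g)=g\,h(z) \bmod\Lambda$ defines a translation cover
$F:M_\cQ\to\R^2/\Lambda$. Comparing areas shows that its degree is $2$.
The singularities of $M_\cQ$ come from the tips, so the branch points
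are $(0,\pm\alpha)$ and the four points of
$$
W=\{(0,\pm1),\,(0,\pm2)\}.
$$
A double cover is totally ramified over each branch point, and $2<4$.
Thus $F$ and $W$ are as in Proposition~\ref{prop: criterion}.

\emph{Optimal dynamics.}
Directions of rational or infinite slope are completely periodic on the
torus, hence on $M_\cQ$. Let $v=(1,\theta)$ with $\theta$ irrational. By
Weyl's theorem the flow on the torus in direction $v$ is uniquely
ergodic, so we need only check that $W$ is spread out.

By Dirichlet's theorem there are coprime $p,q$, with $q$ arbitrarily
large, such that $|q\theta-p|<1/q$. Put $e=(0,1)$, $\delta=1/(4q)$ and
$L=q/4$, so that $c=1/16$. Since $W\subset\Z^2/\Lambda$, it suffices to
show that the corresponding parallelograms centered at the points of
$\Z^2$ are pairwise disjoint in the plane. If two of them meet, the
difference $(m,k)$ of their centers satisfies $|m|<q/2$ and
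$|k-m\theta|<1/(2q)$. Then
$$
|kq-mp|\le q\,|k-m\theta|+|m|\,|q\theta-p|<1,
$$
so $kq=mp$. Hence $q$ divides $m$, which forces $m=k=0$.

\emph{The Veech group.}
All singularities lie over the circle $x=0$, so the holonomy vector of
every saddle connection has an integer first coordinate. Among these
vectors are $(0,1)$, along the upper barrier; $(0,1-\alpha)$, across the
gap between the barriers; and $(1,0)$, from a tip to the wall and back.
So if $(a,b)$ is the top row of a matrix in the Veech group, then $b$,
$b(1-\alpha)$ and $a$ are integers. As $\alpha$ is irrational, $b=0$.
Applying the same argument to the inverse matrix gives $a=\pm1$. The
Veech group is therefore contained in the abelian group
$\left\{\pm\left(\begin{smallmatrix}1&0\\ {*}&1\end{smallmatrix}\right)\right\}$,
and is not a lattice.
\end{proof}

\begin{remark}
The upper barrier cannot be omitted. Without it one recovers the
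examples of \cite{V69}, which have minimal directions that are not
uniquely ergodic; see \cite{MT}.
\end{remark}

\begin{remark}
The surface $M_\cQ$ has a saddle connection with holonomy
$(1,1-\alpha)$, and this direction is not periodic. So $\cQ$ does not
satisfy the stronger form of the dichotomy in which every saddle
connection direction is periodic. That property is not part of
Theorem~\ref{thm: main}, and is not claimed for the examples of
\cite{CW}.
\end{remark}

\section{Non-lattice optimal polygons exist}\label{sec: polygons}

We now prove Theorem~\ref{thm: polygon}. The table is a rhombus with one
quarter removed.

\begin{thm}\label{thm: pentagon}
Let $n\ge5$ be odd, and put $O=(0,0)$, $A=(\cos\frac\pi n,0)$,
$B=(0,\sin\frac\pi n)$. The pentagon $\cQ$ with consecutive vertices
$O,A,B,-A,-B$ has optimal dynamics and is not a lattice polygon.
\end{thm}

The torus will be replaced by the \emph{double $n$-gon}, the surface
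obtained from a regular $n$-gon and its image under $-\Id$ by gluing
parallel sides. We use the following results of Veech \cite{V89}; see
also \cite{MT, Vo}. Write $g_t=\diag(\mathrm{e}^t,\mathrm{e}^{-t})$.

\begin{prop}[Veech]\label{prop: Veech}
The double $n$-gon is a lattice surface. On any lattice surface, with
Veech group $\Gamma$, the following hold.
\begin{enumerate}
\item[(a)] If the vertical flow is not completely periodic, then it is
uniquely ergodic, and there are $t_k\to\infty$ and $\gamma_k\in\Gamma$
such that the sequence $g_{t_k}\gamma_k$ is bounded in $\SL_2(\R)$.
\item[(b)] The moduli (height divided by circumference) of any two
parallel maximal cylinders have a rational ratio.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm: pentagon}]
\emph{The cover.}
Let $\cP$ be the triangle $OAB$. Its reflection group $G$ has order
$4n$. The $2n$ copies of $\cP$ around $A$ form a regular $n$-gon of
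circumradius $1$, and $M=M_\cP$ is the double $n$-gon. The vertex $A$
gives the two centers, $B$ gives the unique singularity, and $O$ gives
the set $W$ of the $n$ midpoints of sides.

The pentagon is the union of the triangles $\sigma\cP$ for
$\sigma\in\{\Id,\,\diag(-1,1),\,-\Id\}\subset G$. Adjacent triangles are
mirror images in their common side, and the reflection group of $\cQ$ is
again $G$. So the formula
$$
F(\sigma z,g)=(z,g\sigma),\qquad z\in\cP,\ g\in G,
$$
respects the gluings and defines a translation cover $F:M_\cQ\to M$ of
degree $3$, branched only over vertices of the copies of $\cP$. The
angle of $\cQ$ at $O$ is $3\pi/2$, so the points over $W$ have cone
angle $6\pi$, and $F$ is totally ramified over $W$. The angle at $-A$ is
$2\pi/n$, so over each center there is a point of cone angle $4\pi$. The
centers are the only nonsingular branch points outside $W$, and $2<n$.
Thus $F$ and $W$ are as in Proposition~\ref{prop: criterion}.

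\emph{Optimal dynamics.}
We first note that every affine automorphism $\psi$ of $M$ permutes $W$.
The involution $\iota$ with derivative $-\Id$ which exchanges the two
$n$-gons fixes exactly $W$ and the singularity. As $M$ has genus
$(n-1)/2\ge2$, a conformal involution with $n+1$ fixed points is the
hyperelliptic involution, which is unique \cite[III.7]{FK}. Both $\iota$
and $\psi\iota\psi^{-1}$ are such involutions, so they are equal, and
$\psi(W)=W$.

Now take a direction which is not completely periodic on $M$, and rotate
the surfaces to make it vertical. By Propositions~\ref{prop: Veech}(a)
and~\ref{prop: criterion}, we need only check that $W$ is spread out.
Choose a disc $D$ about $0\in\R^2$ so small that the discs $w+D$,
$w\in W$, are embedded, free of singularities and disjoint. Applying an
affine automorphism with derivative $\gamma_k$ shows that the ellipses
$w+\gamma_kD$ have the same properties. Since $g_{t_k}\gamma_k$ is
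bounded, there is $\rho>0$ with $g_{t_k}\gamma_kD\supset(-\rho,\rho)^2$
for all $k$. That is,
$$
\gamma_kD\supset(-\delta,\delta)\times(-L,L),\qquad
\delta=\rho\,\mathrm{e}^{-t_k},\quad L=\rho\,\mathrm{e}^{t_k},
$$
and $W$ is spread out with $c=\rho^2$.

\emph{The Veech group.}
Rotate so that the $n$-gons have a horizontal side. Measured from the
center, the vertices have heights $\cos(2\pi j/n)$ in one $n$-gon and
$-\cos(2\pi j/n)$ in the other. So in one of them, the heights nearest
to $0$ from below and from above are $-a$ and $b$, where
$$
a=\sin\frac{3\pi}{2n},\qquad b=\sin\frac{\pi}{2n}.
$$
The trapezoid between these heights and its image under $\iota$ form a
horizontal cylinder $Z$. The branch points inside $Z$ are a center $z_0$
at height $0$, two points of $W$ at height $(b-a)/2$, and the other
center at height $b-a$. Hence the open subcylinders $Z_+$ and $Z_-$,
given by the height intervals $(0,b)$ and $((b-a)/2,0)$, contain no
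branch points.

Let $Z'_\pm$ be a component of $F^{-1}(Z_\pm)$ whose boundary contains
the singularity over $z_0$. It is a cylinder with the same height as
$Z_\pm$, and its circumference is an integer multiple of that of $Z$.
Its other boundary component passes over the singularity of $M$ or over
a point of $W$, so it too contains a singularity. Thus $Z'_+$ and $Z'_-$
are maximal cylinders. The ratio of their moduli is a nonzero rational
multiple of
$$
\frac{a-b}{2b}=\cos\frac\pi n .
$$
This number is irrational, because $2\cos(\pi/n)$ is an algebraic
integer strictly between $1$ and $2$. By
Proposition~\ref{prop: Veech}(b), $M_\cQ$ is not a lattice surface.
\end{proof}

\begin{remark}
For $n=5$, two copies of $\cP$ glued along $OA$ form the triangle which
Cheung, Hubert and Masur \cite{CHM} showed to have minimal directions
that are not uniquely ergodic. Adding the third copy creates the total
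ramification over $W$, and this restores the dichotomy.
\end{remark}

\begin{thebibliography}{HS04}

\bibitem[CHM]{CHM} Y.~Cheung, P.~Hubert and H.~Masur, \emph{Topological
dichotomy and strict ergodicity for translation surfaces}, Ergodic
Theory Dynam. Systems \textbf{28} (2008).

\bibitem[C]{C} M.~Cohen, \emph{Looking for a billiard table which is not
a lattice polygon but satisfies Veech's dichotomy}, M.Sc. thesis,
arXiv:1011.3217.

\bibitem[CW]{CW} M.~Cohen and B.~Weiss, \emph{Parking garages with
optimal dynamics}, Geom. Dedicata \textbf{161} (2012), 157--167.

\bibitem[CP]{CP} J.-P.~Conze and A.~Pi\c{e}kniewska, \emph{On multiple
ergodicity of affine cocycles over irrational rotations},
arXiv:1209.3798.

\bibitem[FK]{FK} H.~Farkas and I.~Kra, \emph{Riemann Surfaces}, 2nd ed.,
Springer, 1992.

\bibitem[FH]{FH} S.~Ferenczi and P.~Hubert, \emph{Minimality and unique
ergodicity of Veech 1969 type interval exchange transformations},
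arXiv:2103.09018.

\bibitem[Fu]{Fu} H.~Furstenberg, \emph{Strict ergodicity and
transformation of the torus}, Amer. J. Math. \textbf{83} (1961).

\bibitem[HT]{HT} W.~P.~Hooper and R.~Trevi\~no, \emph{Indiscriminate
covers of infinite translation surfaces are innocent, not devious},
arXiv:1503.00389.

\bibitem[HS00]{HS00} P.~Hubert and T.~Schmidt, \emph{Veech groups and
polygonal coverings}, J. Geom. Phys. \textbf{35} (2000).

\bibitem[HS04]{HS04} P.~Hubert and T.~Schmidt, \emph{Infinitely
generated Veech groups}, Duke Math. J. \textbf{123} (2004).

\bibitem[Ma]{Ma} H.~Masur, \emph{Hausdorff dimension of the set of
nonergodic foliations of a quadratic differential}, Duke Math. J.
\textbf{66} (1992).

\bibitem[MT]{MT} H.~Masur and S.~Tabachnikov, \emph{Rational billiards
and flat structures}, Handbook of Dynamical Systems, vol.~1A,
North-Holland, 2002.

\bibitem[Mc]{Mc} C.~McMullen, \emph{Diophantine and ergodic foliations
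on surfaces}, J. Topol. \textbf{6} (2013).

\bibitem[Me]{Me} K.~Merrill, \emph{Cohomology of step functions under
irrational rotations}, Israel J. Math. \textbf{52} (1985).

\bibitem[SW]{SW} J.~Smillie and B.~Weiss, \emph{Veech's dichotomy and
the lattice property}, Ergodic Theory Dynam. Systems \textbf{28} (2008).

\bibitem[V69]{V69} W.~Veech, \emph{Strict ergodicity in zero dimensional
dynamical systems and the Kronecker--Weyl theorem mod 2}, Trans. Amer.
Math. Soc. \textbf{140} (1969).

\bibitem[V89]{V89} W.~Veech, \emph{Teichm\"uller curves in moduli space,
Eisenstein series and an application to triangular billiards}, Invent.
Math. \textbf{97} (1989).

\bibitem[Vo]{Vo} Ya.~Vorobets, \emph{Planar structures and billiards in
rational polygons: the Veech alternative}, Russian Math. Surveys
\textbf{51} (1996).

\bibitem[ZK]{ZK} A.~Zemlyakov and A.~Katok, \emph{Topological
transitivity of billiards in polygons}, Math. Notes \textbf{18} (1975).

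\end{thebibliography}

\end{document}
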